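\documentclass{amsart}
\usepackage[hmargin=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\Li}{\operatorname{Li}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{Defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Condensation for the Landau equation for bosons]{Finite time condensation for the Landau equation\\ for bosons in the Coulomb case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Landau equation with Coulomb potential for Bose--Einstein particles, together with its wave kinetic limit. We first prove that the entropy dissipation of an arbitrary distribution is bounded below by a positive constant as soon as its mass exceeds the critical mass associated with its energy. We deduce that, on the torus, no solution whose temperature is below the critical one can be global. No isotropy, spatial homogeneity or smallness is assumed, and the threshold is optimal. In the wave kinetic case every nonzero solution breaks down, within a time of the order predicted in the physics literature. In the spatially homogeneous case we obtain solutions whose $L^\infty$ norm blows up. Finally, if the equation is regularized at high densities, the fraction of the mass predicted by Einstein condenses on a time scale which does not depend on the regularization.
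\end{abstract}

\maketitle

\section{Introduction}

The Landau equation describes a gas of particles which interact through Coulomb (or Newton) forces. We write it
\begin{equation}\label{eq}
\partial_t f+v\cdot\nabla_x f=Q(f),
\end{equation}
\[
Q(f)(v)=\nabla\cdot\int_{\R^3}a(v-w)\big\{n_*\nabla f(v)-n\,\nabla f(w)\big\}\,dw,\qquad
a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),
\]
where $n=n(f(v))$ and $n_*=n(f(w))$. Here $f\ge0$ and $v\in\R^3$. The position $x$ lies in a flat torus $\T^3$ of arbitrary size, equipped with its \emph{normalized} measure. Functions which do not depend on $x$ solve the spatially homogeneous equation.

The function $n$ encodes the statistics: $n(f)=f$ for classical particles, $n(f)=f(1-\varepsilon f)$ for fermions, and $n(f)=f(1+\varepsilon f)$ for bosons (cf.\ \cite{Le,HLP}). This paper is about bosons. After a change of the units of time and length, we may take
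\begin{equation}\label{n}
n(f)=f(\kappa+f),\qquad \kappa\ge0 .
\end{equation}
For $\kappa>0$ this is the Landau--Bose--Einstein equation. The limit case $\kappa=0$ is the wave kinetic Landau equation, which is used in \cite{LPT} to describe the formation of Bose stars.

\medskip

Since $a(z)z=0$, the operator $Q$ conserves mass, momentum and energy. For $\kappa>0$, the entropy density is
\[
s(f)=\Big(1+\frac f\kappa\Big)\log\Big(1+\frac f\kappa\Big)-\frac f\kappa\log\frac f\kappa\ \ge0,\qquad s''=-\frac1n .
\]
With $X=\nabla f/n(f)$ and $X_*=X(w)$, the $H$-theorem reads, at the formal level,
\begin{equation}\label{D}
\frac{d}{dt}\iint s(f)\,dv\,dx=\int D(f)\,dx,\qquad
D(f)=\frac12\iint n\,n_*\,\frac{|(v-w)\times(X-X_*)|^2}{|v-w|^3}\,dv\,dw .
\end{equation}
The dissipation $D$ vanishes on the Bose--Einstein distributions
\begin{equation}\label{BE}
\B(v)=\frac{\kappa\,z\,e^{-b|v-u|^2/2}}{1-z\,e^{-b|v-u|^2/2}},\qquad b>0,\quad u\in\R^3,\quad 0<z\le1 .
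\end{equation}

Let $\Li_p(z)=\sum_{j\ge1}z^jj^{-p}$. The mass of $\B$ is $\kappa(2\pi/b)^{3/2}\Li_{3/2}(z)$, and its second moment about $u$ is $3b^{-1}\kappa(2\pi/b)^{3/2}\Li_{5/2}(z)$. The ratio $\Li_{3/2}/\Li_{5/2}$ is increasing, because $\Li_{3/2}^2\le\Li_{1/2}\Li_{5/2}$. Therefore
\begin{equation}\label{crit}
\int\B\,dv\le c_B\,\kappa^{2/5}\Big(\int\B\,|v|^2dv\Big)^{3/5},\qquad
c_B=\Big(\frac{2\pi}3\Big)^{3/5}\frac{\zeta(3/2)}{\zeta(5/2)^{3/5}} .
\end{equation}
Given a mass $\rho>0$ and an energy $e>0$, we set
\begin{equation}\label{q}
q(\rho,e)=1-c_B\,\kappa^{2/5}e^{3/5}\rho^{-1}.
\end{equation}
The condition $q>0$ means that the gas is colder than the critical temperature. In that case $q$ is the fraction of the mass which equilibrium statistical mechanics places in the condensate. When $\kappa=0$, we always have $q=1$.

\medskip

We recall what is known for the other two statistics. For the classical homogeneous equation, Villani \cite{Vi} constructed global $H$-solutions, and Desvillettes \cite{D} showed that their entropy dissipation controls a weighted Fisher information. Carrapatoso, Desvillettes and He \cite{CDH} turned this into a bound on the \emph{relative} Fisher information, and deduced that $H$-solutions with enough moments relax to the Maxwellian at an explicit rate. The rate was improved in \cite{CM}. Guillen and Silvestre \cite{GS} then proved that smooth solutions do not blow up; see \cite{Ji,DGGL} for rough data. For the inhomogeneous equation, implosions have been constructed for unphysically hard potentials \cite{B+}. For fermions with Coulomb potential, global smooth solutions exist in the homogeneous case \cite{GGZ} and, by a recent theorem of Golding and Henderson \cite{GH}, in the inhomogeneous case.

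For bosons, one expects a condensate to form in finite time. For the Boltzmann--Nordheim equation this was proved by Escobedo and Vel\'azquez \cite{EV1,EV2} and by Lu \cite{Lu}, for solutions which are \emph{spatially homogeneous and isotropic}. Their arguments rely on a monotonicity property which is specific to isotropic solutions. For the Kaniadakis--Quarati model, a Fokker--Planck equation with prescribed coefficients, blow-up was obtained by Toscani \cite{To} for large mass or small energy. Condensation for all supercritical masses was obtained in one-dimensional or isotropic settings in \cite{CHR,Ho}.

For \eqref{eq}--\eqref{n}, Levkov, Panin and Tkachev \cite{LPT} predicted, and observed numerically, condensation after a time proportional to $e^3/\rho^5$. Local weak solutions of the homogeneous equation with $\kappa=0$ were recently constructed in \cite{WK}. To our knowledge, no singularity formation has been proved for \eqref{eq}--\eqref{n}, even for isotropic data.

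\medskip

Our aim is to decide whether the relaxation theory of \cite{CDH} and the regularity theory of \cite{GS,GH} survive for a cold Bose gas. They do not, for any initial datum. The proof is an entropy method. For classical particles, a lower bound on $D$ forces convergence to equilibrium. For cold bosons we find a lower bound which \emph{never vanishes}, in particular not along sequences which concentrate on the equilibrium with a Dirac mass. As the entropy is bounded, the evolution has to stop. The bound holds separately at each point $x$, and for this reason the transport term plays no role.

\section{Main results}

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line and could be computed. Any other dependence is indicated by a subscript.

Let $\V$ be the set of functions $f\ge0$ on $\R^3$ with finite mass and energy whose truncations $\min(\max(f,\lambda),K)$ belong to $W^{1,1}_{loc}$ for all $0<\lambda<K<\infty$. Such a function need not be bounded, nor even square integrable. Its gradient, hence $X$, is defined a.e.\ on $\{f>0\}$.

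For $0\le\lambda<K\le\infty$, we denote by $D_{\lambda,K}(f)\in[0,\infty]$ the integral in \eqref{D} restricted to the pairs such that $\lambda<f(v)<K$ and $\lambda<f(w)<K$. Thus $D=D_{0,\infty}\ge D_{\lambda,K}$.

Our first result is a functional inequality.

\begin{Thm}\label{thm:D}
Let $\kappa\ge0$, and let $f\in\V$ satisfy $\int f\,dv=\rho>0$ and $\int f|v|^2dv\le e$.
\begin{enumerate}[(i)]
\item There is an absolute constant $C_0$ with the following property. If $q=q(\rho,e)>0$, and if
\[
R\ge C_0\,q^{-28},\qquad 0\le\lambda\le R^{-4}\rho^{5/2}e^{-3/2},\qquad \int_{\{f\ge K\}}f\,dv\le R^{-3}\rho,
\]
then $D_{\lambda,K}(f)\ge R^{-5}\rho^{7/2}e^{-3/2}$. In particular,
\begin{equation}\label{gap}
D(f)\ge c\,q^{140}\,\rho^{7/2}e^{-3/2}.
\end{equation}
\item If $A^{-1}\le\kappa\,e^{3/2}\rho^{-5/2}\le A$, then, whatever the sign of $q$,
\[
\inf_\B\|f-\B\|_{L^1}\le C_A\,\rho\,\big(\rho^{-7/2}e^{3/2}D(f)\big)^{1/70},
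\]
where the infimum is taken over the distributions \eqref{BE}.
\end{enumerate}
\end{Thm}

\begin{rem}
We use the method introduced in \cite{D} and refined in \cite{CDH}: the cross product in \eqref{D} is integrated against multipliers in order to solve for $X$, and a pressure tensor is shown to be nearly isotropic (see also \cite{DV}). In those works, the constants depend on an entropy bound which prevents concentration. Here concentration is exactly what happens, so no such bound is available. The new points are a version of the method which needs no information of this kind (Proposition~\ref{prop:inv}), and a Hardy inequality showing that concentration itself produces entropy (Proposition~\ref{prop:conc}). We have not tried to optimize the exponents.
\end{rem}

To apply this inequality, we need only the conservation laws and an entropy inequality. The entropy is not finite when $\kappa=0$, so we also introduce, for $\lambda>0$, the truncated densities $s_\lambda$ defined by
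\begin{equation}\label{sl}
s_\lambda(0)=0,\qquad s_\lambda'(f)=\int_f^\infty\frac{d\sigma}{n(\max(\sigma,\lambda))}.
\end{equation}
They are concave, and $0\le s_\lambda(f)\le 2f/\lambda$. Entropies truncated in the values of $f$ were used for the classical equation in \cite{GGIV}.

\begin{Defi}\label{def}
An \emph{admissible curve} on $[0,T)$ with parameters $\bar\rho,\bar e>0$ is a measurable function $f(t,x,v)\ge0$ such that $f(t,x,\cdot)\in\V$ for a.e.\ $(t,x)$ and, for all $t\in[0,T)$,
\[
\iint f(t)\,dv\,dx=\bar\rho,\qquad \iint f(t)\,|v|^2\,dv\,dx\le\bar e .
\]
When $\kappa>0$, it satisfies the \emph{entropy inequality} if, for all $t$,
\begin{equation}\label{H}
\iint s(f(t))\ge\iint s(f(0))+\int_0^t\!\!\int D(f)\,dx\,dt' .
\end{equation}
It satisfies the \emph{truncated entropy inequalities} if, for all $t$ and all $\lambda>0$,
\begin{equation}\label{TH}
\iint s_\lambda(f(t))\ge\iint s_\lambda(f(0))+\int_0^t\!\!\int D_{\lambda,\infty}(f)\,dx\,dt'-8\pi\lambda\bar\rho\,t .
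\end{equation}
\end{Defi}

Mass, energy and \eqref{H} are the requirements which one places on $H$-solutions \cite{Vi}. For $\kappa>0$, inequality \eqref{TH} implies \eqref{H} by monotone convergence as $\lambda\to0$.

By a \emph{classical solution} on $[0,T)$ we mean a nonzero solution $f\ge0$ of \eqref{eq} such that $f$, $\partial_tf$, $\nabla_xf$, $\nabla_vf$ and $\nabla_v^2f$ are continuous and $O((1+|v|)^{-7})$, locally uniformly in time. Classical solutions are admissible curves satisfying \eqref{TH}, with $\bar\rho$ and $\bar e$ equal to the initial mass and energy (Lemma~\ref{lem:cl}).

We can now state the main theorem. We write
\[
q=q(\bar\rho,\bar e),\qquad \tau=\bar e^{\,3}\bar\rho^{\,-5}.
\]

\begin{Thm}\label{thm:life}
Let $f$ be an admissible curve on $[0,T)$, and assume that $q>0$.
\begin{enumerate}[(i)]
\item If $\kappa>0$ and \eqref{H} holds, then $T\le C\,q^{-144}(1-q)^{-3/2}\,\tau$.
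\item If $\kappa\ge0$ and \eqref{TH} holds, then $T\le C\,q^{-144}\,\tau$.
\end{enumerate}
In particular, no classical solution of the Landau--Bose--Einstein equation below the critical temperature is global. Every classical solution of the wave kinetic Landau equation has a lifespan at most $C\tau$.
\end{Thm}

In the homogeneous case, we construct solutions and identify the breakdown.

\begin{Cor}\label{cor}
Let $\kappa\ge0$, and let $0\le f_0\in L^\infty(\R^3)$ have mass $\bar\rho>0$ and energy $\bar e<\infty$, with $q>0$. Set $m=\|f_0\|_\infty$. Then the spatially homogeneous equation has a weak solution $f$ on an interval $[0,T_*)$, with $f(0)=f_0$, which is bounded on compact subintervals and satisfies
\[
\frac{c}{m(\kappa+m)}\le T_*\le C\,q^{-144}\,\tau,\qquad
\limsup_{t\uparrow T_*}\ (T_*-t)^{1/2}\,\|f(t)\|_\infty>0 .
\]
\end{Cor}

Theorem~\ref{thm:life}(i) says that the mass cannot remain in $L^1$ forever while the entropy inequality holds. Our last result measures how much of it condenses. Suppose that the equation is modified only where $f\ge K$, for instance by replacing $n$ with $f(\kappa+\min(f,K))$. The entropy density of this model equals $s$ on $[0,K]$, and is at most $s$ everywhere. For initial data bounded by $K$, its $H$-theorem thus gives
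\begin{equation}\label{reg}
\int_0^\infty\!\!\int D_{0,K}(f)\,dx\,dt\le S_*,
\end{equation}
where $S_*<\infty$ is the supremum of $\iint s(f)$ over all $f\ge0$ with energy at most $\bar e$.

\begin{Thm}\label{thm:cond}
Let $\kappa>0$, $0<\eta<q$ and $K\ge\exp(C\eta^{-85})$. Let $f$ be an admissible curve on $[0,\infty)$ which satisfies \eqref{reg}. Then
\[
\iint_{\{f(t)\ge\sqrt K\}}f(t)\,dv\,dx\ \ge\ (q-\eta)\,\bar\rho
\]
for all $t$ outside a set of measure at most $C\,\eta^{-144}(1-q)^{-3/2}\,\tau$.
\end{Thm}

The mass in question sits on a set of measure at most $\bar\rho K^{-1/2}$, and the bound on the exceptional times does not depend on $K$.

\begin{rem}
\begin{enumerate}
\item The threshold $q>0$ is optimal: if $q\le0$, a distribution \eqref{BE} has mass $\bar\rho$ and energy $\bar e$, and is stationary. By Galilean invariance, the energy of a classical solution may be measured in the frame of its mean velocity.
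\item The time scale $\tau$ is optimal as well. For a Gaussian datum with $q\ge1/2$, both bounds on $T_*$ in Corollary~\ref{cor} are of order $\tau$. This is the law predicted in \cite{LPT}.
\item The equation enters Theorem~\ref{thm:life} only through Definition~\ref{def}. The theorem therefore also covers bounded domains with specular reflection, and a repulsive Vlasov--Poisson force, for solutions which satisfy these bounds.
\item The use of entropy to push a supercritical solution towards a singular state goes back to \cite{EV2,Lu}; see also \cite{CHR}. There, a separate argument is needed to reach the singularity in finite time. Here \eqref{gap} does both.
\item Several questions are left open. We do not develop a Cauchy theory for $x$-dependent data, nor for the regularized models. We do not construct a continuation containing a Dirac mass. We do not decide which solutions with $q\le0$ are global. Finally, we make no claim on the open problems of the classical equation $n(f)=f$.
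\end{enumerate}
\end{rem}

\section{Entropy dissipation estimate}

We prove here Theorem~\ref{thm:D}. Write $f(v)=\rho r^{-3}\tilde f(v/r)$, with $r=(e/\rho)^{1/2}$. Then $\tilde f$ has mass $1$ and energy at most $1$. The parameters $\kappa,\lambda,K$ are divided by $\rho^{5/2}e^{-3/2}$, the dissipation is divided by $\rho^{7/2}e^{-3/2}$, and $q$ is unchanged. We may thus assume $\rho=e=1$.

We study the functions $f\in\V$ which satisfy, with $\lambda=R^{-4}$ and some $K<\infty$,
\begin{equation}\label{HR}
\int f=1,\qquad\int f|v|^2\le1,\qquad\int_{\{f\ge K\}}f\le R^{-3},\qquad D_{\lambda,K}(f)\le R^{-5}.
\tag{$\mathrm H_R$}
\end{equation}
The number $R$ is always taken larger than a suitable absolute constant. We write $B_r$ for the ball of radius $r$ centred at $0$.

With $\Lambda_0=1/150$, the energy bound gives
\begin{equation}\label{bulk}
\int_{B_2\cap\{f>\Lambda_0\}}f\ \ge\ \frac34-\Lambda_0|B_2|\ \ge\ \frac12 .
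\end{equation}
In particular $K>\Lambda_0>4\lambda$. We set
\[
\Omega=\{\lambda<f<K\},\qquad F=\min(\max(f,\lambda),K),\qquad g=F-\lambda .
\]
Then $0\le g\le f$ and $\nabla g=nX\one_\Omega$. Since $f-g\le\lambda+f\one_{\{f\ge K\}}$, we have
\[
\int_{B_R}g\ \ge\ 1-R^{-2}-\lambda|B_R|-R^{-3}\ \ge\ 1-5/R .
\]
Consequently, if a bounded matrix valued function $M$ is equal to a constant $M_0$ on $B_R$, then
\begin{equation}\label{avg}
\int g\,M\,dv=M_0+O\big(R^{-1}\sup|M|\big).
\end{equation}

The proof consists of three propositions. The first one does not use the particular form of $n$.

\begin{Prop}\label{prop:inv}
Under \eqref{HR}, there exist $\beta>0$ and $u\in\R^3$, with $|u|\le4$, such that
\begin{equation}\label{fisher}
\int_{\Omega\cap B_R}n\,|X+\beta(v-u)|^2\le C\beta R^{-2},\qquad
\int_{\Omega\cap B_R}n\,|v-u|^2\le\frac4\beta .
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1. Solving for $X$.} Let $\phi(v)=\min(1,(2-|v|/R)_+)$ and $\omega=\phi\,n\,\one_\Omega$, so that $\omega X=\phi\nabla g$. The weight $\omega$ is bounded and supported in $\overline{B_{2R}}$. It is not zero: otherwise $g$ would be constant on $B_{2R}$, and $\int g\ge8(1-5/R)>1$.

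Let $w_0$ be the barycentre of $\omega$. Write $y=v-w_0$, $y_*=w-w_0$, and
\[
P=\int\omega\,y\otimes y\,dv,\qquad p=\tfrac13\operatorname{tr}P>0,\qquad N=3pI-P .
\]
Note that $\int\omega y=0$ and $|y||\nabla\phi|\le4$. We denote by $\|\cdot\|$ the norm of $L^2(\omega\,dv)$. For a.e.\ $v\in\Omega$, define
\[
Z(v)=\int\omega(w)\;y_*\times\big[(v-w)\times(X-X_*)\big]\,dw .
\]
By the Cauchy--Schwarz inequality, and since $|v-w|\le4R$ on the support of $\omega\otimes\omega$,
\begin{equation}\label{Z}
\|Z\|^2\le3p\cdot(4R)^3\cdot2D_{\lambda,K}(f)\le Cp\,R^{-2}.
\end{equation}

We now compute $Z$. As $v-w=y-y_*$ and $\int\omega y=0$, the terms containing $X$ give
\[
-\int\omega(w)\,y_*\times(y_*\times X)\,dw=NX .
\]
In the terms containing $X_*$, we use $\omega X=\phi\nabla g$ and integrate by parts. Since
\[
\sum_j\partial_{w_j}\big(y_*\times[(v-w)\times e_j]\big)=2(v-w),
\]
they give $\int g(w)\,M(w)(v-w)\,dw$, where $M(w)$ is the linear map
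\[
M(w)\xi=2\phi(w)\,\xi+y_*\times(\xi\times\nabla\phi(w)).
\]
We have $|M|\le6$, and $M=2I$ on $B_R$. By \eqref{avg}, $L:=\int gM=2I+O(R^{-1})$. Moreover $|\int g\,M(w)w\,dw|\le6\int f|w|\le6$. Hence $u:=L^{-1}\int g\,M(w)w\,dw$ satisfies $|u|\le4$, and
\begin{equation}\label{solve}
Z=NX+L(v-u).
\end{equation}

\emph{Step 2. Isotropy of $P$.} By \eqref{avg},
\[
\int\omega\,X\otimes y=-\int g\,(\phi I+\nabla\phi\otimes y)=-I+O(R^{-1}).
\]
We also have $\int\omega\,(v-u)\otimes y=P$. We take the tensor product of \eqref{solve} with $y$ and integrate against $\omega$. The left-hand side is at most $\|Z\|(3p)^{1/2}\le Cp/R$ in norm. As $|N|,|P|\le3p$, we obtain
\[
3(P-pI)=-N+2P=O(p/R).
\]
Thus $N=2p\,(I+O(R^{-1}))$.

\emph{Step 3. Conclusion.} Let $\beta=1/p$ and $W=\beta^{1/2}\|v-u\|<\infty$. By \eqref{solve},
\[
X+\beta(v-u)=N^{-1}Z+(\beta I-N^{-1}L)(v-u),\qquad \beta I-N^{-1}L=O(\beta/R).
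\]
Together with \eqref{Z}, this yields
\begin{equation}\label{W}
\|X+\beta(v-u)\|\le CR^{-1}\beta^{1/2}(1+W).
\end{equation}
On the other hand, by \eqref{avg} again,
\[
\int\omega\,X\cdot(v-u)=-\int g\,\big(3\phi+\nabla\phi\cdot(v-u)\big)=-3+O(R^{-1}).
\]
It follows that
\[
W^2=\int\omega\,\big(X+\beta(v-u)\big)\cdot(v-u)+3+O(R^{-1})\le3+CR^{-1}(1+W)^2 .
\]
Hence $W\le2$ for $R$ large, and \eqref{fisher} follows from \eqref{W}.
\end{proof}

At this stage $\beta$ could be arbitrarily small, which would correspond to a concentrated $f$. The next proposition excludes concentration by an argument in which $\beta$ cancels. From now on, we write
\[
y=v-u,\qquad B'=\{|y|<R/2\}\subset B_R,\qquad\Theta(\sigma)=\int_\lambda^\sigma\frac{\sigma'-\lambda}{n(\sigma')}\,d\sigma' .
\]
Since $n$ is increasing, and $\sigma'-\lambda\ge\sigma'/2$ for $\sigma'\ge2\lambda$, we have
\begin{equation}\label{Theta}
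\Theta(\sigma)\ge\frac{(\sigma-\lambda)^2}{2n(\sigma)}\quad(\sigma\ge\lambda),\qquad
\Theta(\sigma)\ge\frac12\log\frac{\kappa+\sigma}{\kappa+2\lambda}\quad(\sigma\ge2\lambda).
\end{equation}

\begin{Prop}\label{prop:conc}
Under \eqref{HR}, we have
\begin{equation}\label{J}
J:=\int_{B'}\frac{\Theta(F)}{|y|^2}\,dv\le C\beta,
\end{equation}
and, for all $\Lambda>2\lambda$,
\begin{equation}\label{levels}
\int_{\{f>\Lambda\}}f\le C\Big(\log\frac{\kappa+\Lambda}{\kappa+2\lambda}\Big)^{-1/2}+CR^{-2}.
\end{equation}
In particular, there is an absolute constant $R_1$ such that $(\mathrm H_{R_1})$ cannot hold if $\kappa\le R_1^{-4}$.
\end{Prop}

\begin{proof}
The function $\theta=\Theta(F)$ is nonnegative, bounded, and belongs to $W^{1,1}(B')$, with $\nabla\theta=gX\one_\Omega$. In particular $J<\infty$.

Let $r_0=R/2$. Along almost every ray issued from $u$, the function $(r-r^3/r_0^2)\,\theta$ vanishes at $r=0$ and at $r=r_0$. Integrating its derivative in $r$, and then over the directions, we get
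\[
J\le\frac3{r_0^2}\int_{B'}\theta+\int_{B'}\frac{|\nabla\theta|}{|y|}.
\]
By the energy bound,
\[
|\{f>\lambda\}|\le|B_{R^{4/5}}|+\lambda^{-1}R^{-8/5}\le6R^{12/5}\le|B'|/2 .
\]
So $\theta$ vanishes on half of $B'$, and Poincar\'e's inequality gives
\[
\int_{B'}\theta\le Cr_0\int_{B'}|\nabla\theta|\le Cr_0^2\int_{B'}\frac{|\nabla\theta|}{|y|}.
\]
We write $|X|\le\beta|y|+|X+\beta y|$, and use \eqref{fisher} and the first bound in \eqref{Theta}:
\begin{align*}
J\le C\int_{B'\cap\Omega}\frac{g|X|}{|y|}
&\le C\beta\int g+C\Big(\int_{B'\cap\Omega}n|X+\beta y|^2\Big)^{1/2}\Big(\int_{B'\cap\Omega}\frac{g^2}{n|y|^2}\Big)^{1/2}\\
&\le C\beta+C(\beta J)^{1/2}.
\end{align*}
This proves \eqref{J}.

Next, since $f^2\le n$,
\[
\int_{B'\cap\{\Lambda<f<K\}}f\le\Big(\int_{B'\cap\Omega}n|y|^2\Big)^{1/2}\Big(\frac{J}{\Theta(\Lambda)}\Big)^{1/2}
\le\Big(\frac4\beta\cdot\frac{C\beta}{\Theta(\Lambda)}\Big)^{1/2}.
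\]
The mass of $f$ outside $B'$, or on $\{f\ge K\}$, is at most $CR^{-2}$. The second bound in \eqref{Theta} then gives \eqref{levels}.

Finally, if $\kappa\le R^{-4}$, then \eqref{bulk} and \eqref{levels} with $\Lambda=\Lambda_0$ yield
\[
\tfrac12\le C\big(\log(\Lambda_0R^4/3)\big)^{-1/2}+CR^{-2}.
\]
This is false for $R=R_1$ large enough.
\end{proof}

When $\kappa$ is not small, we compare $f$ with a Bose--Einstein distribution.

\begin{Prop}\label{prop:BE}
Let $A^{-1}\le\kappa\le A$. There exists $R_A$ such that, if \eqref{HR} holds with $R\ge R_A$, then some distribution $\B$ of the form \eqref{BE} satisfies
\[
\|f-\B\|_{L^1}\le C_AR^{-1/14},\qquad\int\B\,|v|^2\le1+C_AR^{-1/28}.
\]
\end{Prop}

\begin{proof}
In this proof all constants may depend on $A$, and $R$ is large in terms of $A$.

\emph{Step 1. Bounds on $\beta$.} By \eqref{bulk}, $\int_{B_2\cap\Omega}f\ge1/3$. Since $\int_{B_2}|y|^{-2}\le8\pi$, the Cauchy--Schwarz inequality and \eqref{fisher} give $1/9\le32\pi/\beta$. Thus $\beta\le C$.

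By \eqref{levels}, there is $\Lambda_1=\Lambda_1(A)$ such that $\int_{\{f>\Lambda_1\}}f\le1/4$. By \eqref{bulk}, the set $B_2\cap\{\Lambda_0<f\le\Lambda_1\}$ then has measure at least $1/(4\Lambda_1)$. On this set $|y|\le6$ and $\Theta(F)\ge\Theta(\Lambda_0)\ge c$. Hence $J\ge c$, and $\beta\ge c$ by \eqref{J}. We set $b=\kappa\beta\in[c,C]$.

\emph{Step 2. A Gaussian approximation.} Let
\[
k=\frac F{\kappa+F}\in(0,1),\qquad\gamma=e^{-b|y|^2/2},\qquad B''=\{|y|<R^{2/5}\}\subset B_R .
\]
We have $\nabla\log k=\kappa X\one_\Omega$. Moreover $\kappa^2k\le n$ on $\Omega$, $k\le\lambda/\kappa$ on $\{f\le\lambda\}$, and $k\le f/\kappa$ on $\{f\ge K\}$. Therefore
\[
\int_{B''}k\,|\nabla\log k+by|^2\le\int_{\Omega\cap B_R}n|X+\beta y|^2+C\lambda\int_{B''}|y|^2+CR^{4/5}\int_{\{f\ge K\}}f\le CR^{-2}.
\]
The left-hand side equals $4\int_{B''}|\nabla\psi|^2\gamma$, where $\psi=(k/\gamma)^{1/2}$.

On a convex set, the measure $\gamma\,dv$ satisfies Poincar\'e's inequality $\int|\psi-\bar\psi|^2\gamma\le b^{-1}\int|\nabla\psi|^2\gamma$, where $\bar\psi$ is the mean of $\psi$ for this measure \cite{BL}. With $z_0=\bar\psi^2>0$, we get
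\[
\|\sqrt k-\sqrt{z_0\gamma}\|_{L^2(B'')}\le CR^{-1}.
\]

Suppose that $\ell=\log z_0>0$. On the ball $\{b|y|^2\le\min(\ell,1)\}\subset B''$, we have $\sqrt{z_0\gamma}-\sqrt k\ge e^{\ell/4}-1\ge\ell/4$. Hence $\ell^2\min(\ell,1)^{3/2}\le CR^{-2}$, that is, $\ell\le CR^{-4/7}$.

In all cases, with $z=\min(z_0,1)$ and $k'=z\gamma$, we obtain $\|\sqrt k-\sqrt{k'}\|_{L^2(B'')}\le CR^{-1/2}$. The functions $k$ and $k'$ are bounded by $1$, and their integrals over $B''$ are bounded by $C$. So
\begin{equation}\label{kk}
\|k-k'\|_{L^1(B'')}+\|k-k'\|_{L^2(B'')}\le CR^{-1/2}.
\end{equation}

\emph{Step 3. Back to $f$.} Let $\B=\kappa k'/(1-k')$, which is of the form \eqref{BE}. It satisfies
\[
\B\le C|y|^{-2},\qquad\int\B\,(1+|v|^4)\le C,\qquad F-\B=\kappa^{-1}(k-k')(\kappa+F)(\kappa+\B).
\]
Let $0<\delta\le1$. We split $\R^3$ into four regions.
\begin{itemize}
\item On $B''\cap\{|y|\ge\delta\}\cap\{f<K\}$, we have $\kappa+\B\le C\delta^{-2}$ and $F\le\lambda+f\one_\Omega$. By \eqref{fisher}, the $L^2$ norm of $f\one_\Omega$ on this set is at most $C\delta^{-1}$. Using \eqref{kk} and $|f-F|\le\lambda$, we find $\int|f-\B|\le C\delta^{-3}R^{-1/2}$.
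\item On $B''\cap\{|y|\ge\delta\}\cap\{f\ge K\}$, we have $\B\le C\delta^{-2}f$, because $K>\Lambda_0$. Hence $\int|f-\B|\le C\delta^{-2}R^{-3}$.
\item On $\{|y|<\delta\}$, we have $\int\B\le C\delta$. By \eqref{fisher} and the Cauchy--Schwarz inequality, $\int f\le C\lambda+R^{-3}+C\delta^{1/2}$.
\item Outside $B''$, the second moments give $\int(f+\B)\le CR^{-4/5}$.
\end{itemize}
The choice $\delta=R^{-1/7}$ gives $\|f-\B\|_{L^1}\le CR^{-1/14}$.

Finally, for any $r>0$,
\[
\int\B|v|^2\le\int f|v|^2+r^2\|f-\B\|_{L^1}+r^{-2}\int\B|v|^4 ,
\]
and we take $r=R^{1/56}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
(i) Assume that the hypotheses hold and that $D_{\lambda,K}(f)<R^{-5}$. We increase $\lambda$ to $R^{-4}$ and, if $K=\infty$, we replace $K$ by a large finite number. This can only decrease $D_{\lambda,K}(f)$, so \eqref{HR} holds.

Take $C_0\ge R_1$. Since $q\le1$, we have $R\ge R_1$, and \eqref{HR} implies $(\mathrm H_{R_1})$. By Proposition~\ref{prop:conc}, $\kappa>R_1^{-4}$. Since $q>0$, we also have $\kappa<c_B^{-5/2}$. Thus Proposition~\ref{prop:BE} applies with an absolute constant $A$, provided $C_0\ge R_A$. Applying \eqref{crit} to $\B$, and recalling that $c_B\kappa^{2/5}=1-q$, we get
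\[
1-CR^{-1/14}\le\int\B\le(1-q)\big(1+CR^{-1/28}\big).
\]
Hence $q\le CR^{-1/28}\le CC_0^{-1/28}q$, which is false if $C_0$ is large enough. Estimate \eqref{gap} is the case $\lambda=0$, $K=\infty$, $R=C_0q^{-28}$.

(ii) Condition \eqref{HR} holds, for some finite $K$, whenever $R^{-5}\ge D(f)$. If $D(f)\le R_A^{-5}$, we apply Proposition~\ref{prop:BE} with $R=D(f)^{-1/5}$, or with $R\to\infty$ if $D(f)=0$. Otherwise the estimate is trivial, since the infimum is at most $1$.
\end{proof}

\section{Entropy inequalities and bounded solutions}

We check in this section that Definition~\ref{def} is satisfied by actual solutions. We use the vector field $b(z)=\nabla\cdot a(z)=-2z/|z|^3$, which satisfies $\nabla\cdot b=-8\pi\delta_0$. With this notation,
\[
Q(f)=\nabla\cdot\big((a*n)\nabla f-n\,(b*f)\big).
\]

\begin{lem}\label{lem:cl}
A classical solution of \eqref{eq} is an admissible curve, and satisfies \eqref{TH}.
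\end{lem}

\begin{proof}
The conservation of mass and energy follows from the symmetry in $(v,w)$ and from $a(z)z=0$. The transport term does not contribute to $\frac d{dt}\iint s_\lambda(f)$, so we fix $x$.

Write $n(\max(f,\lambda))=n+h$, where $h=(n(\lambda)-n(f))_+$, and let $Y=\nabla f/(n+h)$. Then
\[
nY=\nabla G_1(f),\qquad hY=\nabla G_2(f),\qquad 0\le G_1(f)\le f,\qquad0\le G_2(f)\le\lambda,
\]
where $G_1,G_2$ are the primitives of $n/(n+h)$ and $h/(n+h)$ which vanish at $0$. With $a=a(v-w)$, we compute
\begin{align*}
\int s_\lambda'(f)\,Q(f)\,dv
&=\iint Y\cdot a\,\big\{n_*(n+h)Y-n(n_*+h_*)Y_*\big\}\\
&=\frac12\iint nn_*\,(Y-Y_*)\cdot a\,(Y-Y_*)+\iint n_*h\,Y\cdot aY\\
&\qquad-\iint\nabla G_1(f)(v)\cdot a\,\nabla G_2(f)(w).
\end{align*}
Since $Y=X$ on $\{f>\lambda\}$, the first term is at least $D_{\lambda,\infty}(f)$. The second term is nonnegative. After two integrations by parts, the third one equals
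\[
-8\pi\int G_1(f)\,G_2(f)\,dv\ \ge\ -8\pi\lambda\int f\,dv .
\]
Integrating in $x$ and $t$ gives \eqref{TH}.
\end{proof}

\begin{lem}\label{lem:loc}
Let $0\le f_0\in L^\infty(\R^3)$ be nonzero, with finite mass and energy. Set $m=\|f_0\|_\infty$ and $T_0=[100\pi\,m(\kappa+m)]^{-1}$. Then the homogeneous equation has a distributional solution on $[0,T_0]$ with initial datum $f_0$, such that $0\le f\le2m$ and $\nabla f\in L^2(0,T_0;L^2_{loc})$. It is continuous in time for the weak topology of $L^1$, it is an admissible curve with parameters the mass and energy of $f_0$, and it satisfies \eqref{TH}.
\end{lem}

\begin{proof}
\emph{Step 1. Approximation.} For $0<\epsilon\le1$, let
\[
a^\epsilon=\frac{|z|^2I-z\otimes z}{(|z|^2+\epsilon^2)^{3/2}},\qquad
b^\epsilon=\nabla\cdot a^\epsilon=\frac{-2z}{(|z|^2+\epsilon^2)^{3/2}},\qquad
c^\epsilon=-\nabla\cdot b^\epsilon=\frac{6\epsilon^2}{(|z|^2+\epsilon^2)^{5/2}} .
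\]
Note that $c^\epsilon\ge0$ and $\int c^\epsilon=8\pi$. Choose $f_0^\epsilon\in C_c^\infty$ with $0\le f_0^\epsilon\le m$ and $\int|f_0^\epsilon-f_0|(1+|v|^2)\to0$. Consider
\[
\partial_tf=\nabla\cdot\big((a^\epsilon*n+\epsilon I)\nabla f-n\,(b^\epsilon*f)\big),\qquad f(0)=f_0^\epsilon .
\]
This equation is uniformly parabolic. All the derivatives of $a^\epsilon*n$ and $b^\epsilon*f$ are bounded in terms of $\|f\|_1$ and $\|f\|_\infty$. The usual iteration therefore provides a smooth, nonnegative, rapidly decaying solution $f^\epsilon$, which exists as long as it stays bounded.

In nondivergence form, the only zeroth order term is $n\,(c^\epsilon*f)$. By the maximum principle, $\|f^\epsilon(t)\|_\infty$ is at most the solution of $\mu'=8\pi\mu^2(\kappa+\mu)$ with $\mu(0)=m$. Hence $f^\epsilon\le2m$ on $[0,T_0]$. The mass is conserved, and the energy increases at the rate $6\epsilon\int f^\epsilon$.

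\emph{Step 2. Compactness.} By the energy bound, half of the mass stays in a fixed ball. As $f^\epsilon\le2m$, a quarter of the mass lies in this ball and outside the tube of a fixed small radius around any given line. Since $n\ge f^2$, it follows that $a^\epsilon*n\ge c_rI$ on each ball $B_r$, uniformly in $\epsilon$ and $t$.

Multiplying the equation by $f^\epsilon$, we get
\[
\frac12\frac d{dt}\int(f^\epsilon)^2+\int\nabla f^\epsilon\cdot(a^\epsilon*n)\nabla f^\epsilon\le\int(c^\epsilon*f^\epsilon)\int_0^{f^\epsilon}n(\sigma)\,d\sigma\,dv\le C_{f_0,\kappa}.
\]
So $\nabla f^\epsilon$ is bounded in $L^2(0,T_0;L^2_{loc})$. The coefficients $a^\epsilon*n$ and $b^\epsilon*f^\epsilon$ are uniformly bounded.

By the Aubin--Lions lemma and the energy bound, a subsequence converges to some $f$ in $L^1((0,T_0)\times\R^3)$ and a.e., and weakly in $L^1(\R^3)$ uniformly in $t$. The coefficients converge boundedly and, along a further subsequence, a.e. Therefore $f$ solves the equation. It has the mass of $f_0$, and at most its energy.

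\emph{Step 3. Entropy.} The computation of Lemma~\ref{lem:cl} applies to $f^\epsilon$. The viscosity gives a nonnegative contribution, and the last term becomes $-\int G_1\,(c^\epsilon*G_2)\ge-8\pi\lambda\int f^\epsilon$.

The functional $\int s_\lambda(f)$ is concave and Lipschitz on $L^1$, hence weakly upper semicontinuous. The function $n+h$ is continuous in $f$ and bounded below. So $\sqrt{nn_*}\,(a^\epsilon)^{1/2}(Y-Y_*)$ converges weakly in $L^2$ on compact sets away from $\{v=w\}$. By lower semicontinuity of the norm, \eqref{TH} holds in the limit.
\end{proof}

\section{Large time behaviour}

We first integrate Theorem~\ref{thm:D} in $x$. The concavity of $e\mapsto e^{3/5}$ ensures that a globally supercritical gas is locally supercritical on a set carrying a fixed fraction of the mass.

\begin{lem}\label{lem:x}
Let $0<\eta\le1$ and $R=C_0(\eta/2)^{-28}$. Let $f(x,\cdot)\in\V$ for a.e.\ $x$, with
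\[
\iint f\le\bar\rho,\qquad\iint f|v|^2\le\bar e,\qquad\iint f-c_B\kappa^{2/5}\bar e^{\,3/5}\ge\eta\bar\rho .
\]
Assume that
\[
0\le\lambda\le R^{-4}(\eta/8)^{5/2}\,\bar\rho^{\,5/2}\bar e^{\,-3/2},\qquad\iint_{\{f\ge K\}}f\le R^{-3}\eta\bar\rho/8 .
\]
Then
\[
\int D_{\lambda,K}(f)\,dx\ge c\,\eta^{144}\,\bar\rho^{\,7/2}\bar e^{\,-3/2}.
\]
\end{lem}

\begin{proof}
Let $\rho(x)$ and $e(x)$ be the mass and energy of $f(x,\cdot)$. We discard the points where $\rho(x)=0$, and set $q(x)=q(\rho(x),e(x))\le1$.

Jensen's inequality gives $\int e^{3/5}dx\le\bar e^{\,3/5}$, so that $\int\rho(x)\,q(x)\,dx\ge\eta\bar\rho$. Hence the set $\{q(x)\ge\eta/2\}$ carries a mass at least $\eta\bar\rho/2$.

We remove two subsets from it.
\begin{itemize}
\item The points where $\rho^{5/2}e^{-3/2}<R^4\lambda$. They carry a mass at most $(R^4\lambda)^{2/5}\bar e^{\,3/5}\le\eta\bar\rho/8$.
\item The points where $\int_{\{f\ge K\}}f\,dv>R^{-3}\rho$. They carry a mass at most $\eta\bar\rho/8$.
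\end{itemize}
The remaining set $G$ satisfies $\int_G\rho\ge\eta\bar\rho/4$. On $G$, Theorem~\ref{thm:D}(i) gives
\[
D_{\lambda,K}(f)\ge R^{-5}\rho^{7/2}e^{-3/2}.
\]
By H\"older's inequality,
\[
\frac{\eta\bar\rho}4\le\Big(\int_G\rho^{7/2}e^{-3/2}\Big)^{2/7}\Big(\int e^{3/5}\Big)^{5/7}\le\Big(\int_G\rho^{7/2}e^{-3/2}\Big)^{2/7}\bar e^{\,3/7}.
\]
Since $R^{-5}=c\,\eta^{140}$, the lemma follows.
\end{proof}

We also need the size of $S_*$. For $\kappa>0$ and every $\theta>0$, the concavity of $s$ gives
\[
s(f)\le\theta f/\kappa-\log(1-e^{-\theta}).
\]
Taking $\theta=\alpha|v|^2$, we find $S_*\le\alpha\bar e/\kappa+C\alpha^{-3/2}$ for all $\alpha>0$. We optimize in $\alpha$ and use \eqref{q}:
\begin{equation}\label{S}
S_*\le C(\bar e/\kappa)^{3/5}=C\,(1-q)^{-3/2}\,\bar\rho^{\,-3/2}\bar e^{\,3/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:life}]
(i) For a.e.\ $t$, Lemma~\ref{lem:x} applies with $\eta=q$, $\lambda=0$ and $K=\infty$. Since $s\ge0$, inequality \eqref{H} gives
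\[
c\,q^{144}\,\bar\rho^{\,7/2}\bar e^{\,-3/2}\,t\le S_*\qquad\text{for all }t<T .
\]
We conclude by \eqref{S}.

(ii) If $q<1/2$, then $\kappa>0$ and \eqref{H} holds, so the claim follows from (i).

If $q\ge1/2$, we apply Lemma~\ref{lem:x} with $\eta=1/2$, $K=\infty$ and $\lambda=c_1\bar\rho^{\,5/2}\bar e^{\,-3/2}$. For every small enough absolute constant $c_1$, we obtain
\[
\int D_{\lambda,\infty}(f)\,dx\ge c_2\,\bar\rho^{\,7/2}\bar e^{\,-3/2},
\]
where $c_2$ does not depend on $c_1$. We fix $c_1\le c_2/(16\pi)$. Then \eqref{TH} and the bounds $0\le s_\lambda(f)\le2f/\lambda$ give
\[
\frac{c_2}2\,\bar\rho^{\,7/2}\bar e^{\,-3/2}\,t\le\frac{2\bar\rho}\lambda=\frac2{c_1}\,\bar\rho^{\,-3/2}\bar e^{\,3/2}\qquad\text{for all }t<T .
\]
Hence $T\le C\tau$. The assertions on classical solutions follow from Lemma~\ref{lem:cl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We apply Lemma~\ref{lem:loc} repeatedly, on the intervals $[t_j,t_{j+1}]$ defined by
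\[
t_0=0,\qquad t_{j+1}-t_j=[100\pi\,m_j(\kappa+m_j)]^{-1},\qquad m_j=\|f(t_j)\|_\infty .
\]
Let $T_*=\lim t_j\ge t_1$. The inequalities \eqref{TH} add up over consecutive intervals. We thus obtain a solution on $[0,T_*)$ which is admissible and satisfies \eqref{TH}. By Theorem~\ref{thm:life}(ii), $T_*\le Cq^{-144}\tau$.

Finally, $m_j(\kappa+m_j)\ge[100\pi(T_*-t_j)]^{-1}$. Therefore $m_j\to\infty$, and $\liminf_j(T_*-t_j)^{1/2}m_j>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Fix a time $t$ at which $f(t,x,\cdot)\in\V$ for a.e.\ $x$, and at which the conclusion fails. Since
\[
\int_{\sqrt K}^K|\{f\ge\sigma\}|\,d\sigma\le\bar\rho,
\]
there exists $L\in[\sqrt K,K]$ such that $L\,|\{f\ge L\}|\le2\bar\rho/\log K$.

Let $\tilde f=\min(f,L)$. Its mass is at least that of $f$ on $\{f<\sqrt K\}$. Therefore
\[
\iint\tilde f\ge(1-q+\eta)\bar\rho=c_B\kappa^{2/5}\bar e^{\,3/5}+\eta\bar\rho .
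\]
With $R=C_0(\eta/2)^{-28}$, the assumption $\log K\ge C\eta^{-85}$ gives
\[
\iint_{\{\tilde f\ge L\}}\tilde f\le\frac{2\bar\rho}{\log K}\le R^{-3}\eta\bar\rho/8 .
\]
We can thus apply Lemma~\ref{lem:x} to $\tilde f$, with $\lambda=0$ and $L$ in place of $K$:
\[
\int D_{0,K}(f)\,dx\ge\int D_{0,L}(\tilde f)\,dx\ge c\,\eta^{144}\,\bar\rho^{\,7/2}\bar e^{\,-3/2}.
\]
By \eqref{reg} and \eqref{S}, the set of such times has measure at most $C\eta^{-144}(1-q)^{-3/2}\tau$.
\end{proof}

\end{document}
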